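\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\s}{\mathfrak s}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tun}{\mathrm{Tun}}
\newcommand{\CFa}{\widehat{CF}}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\hq}{/\!\!/}

\title[Invariants for families of three-manifolds]{Holomorphic polygons and invariants for families of three-manifolds}
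\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Heegaard Floer complexes of a closed three-manifold with a framed basepoint are natural to all orders. Over $\Z$, and in every $\SpinC$ structure, counts of holomorphic polygons assemble them into local systems of chain complexes over the classifying space of the diffeomorphism group. Along the way, we identify this classifying space with the nerve of a poset of Heegaard splittings.
\end{abstract}

\maketitle

\section{Introduction}

Fix a $\SpinC$ structure $\s$ on a closed three-manifold $Y$, always connected and oriented. Ozsv\'ath and Szab\'o \cite{OS1} associate to a Heegaard diagram for $Y$ four complexes of $\Z[U]$-modules, $CF^-$, $CF^\infty$, $CF^+$ and $\CFa$, and prove that their homology depends only on $(Y,\s)$. Here we prove the corresponding theorem for families of three-manifolds, at the chain level and over a base of any dimension.

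Juh\'asz, Thurston and Zemke \cite{JTZ} showed, over $\F_2$, that the maps relating two diagrams of a based three-manifold are well defined up to chain homotopy. Gartner \cite{Ga} proved this over $\Z$ up to sign, and Abouzaid and Manolescu \cite{AM} removed the sign. These are statements of first order: they supply homotopies, but no relations among the homotopies. Naturality of second and higher order has remained open; see \cite{HM}, \cite{Ma} and the introduction to \cite{HHSZ}. Hendricks, Lipshitz and Sarkar \cite{HLS} constructed coherent homotopies of all orders for a group acting on a fixed symplectic manifold. The difficulty in general is that the Heegaard surface, and its genus, must vary.

A \emph{local system} over a space $P$ will mean a functor from the singular simplicial set of $P$ to the $\infty$-category of $\Z/2$-graded complexes of $\Z[U]$-modules, with quasi-isomorphisms inverted. It assigns a complex to each point, a quasi-isomorphism to each path, a homotopy to each triangle, and so on. Fix a parametrized ball $B\subset Y$. Let $\Diff(Y,B)$ be the group of diffeomorphisms which are the identity on $B$, and let $\Diff(Y,B;\s)$ be the stabilizer of $\s$. A \emph{family} $(\cY,\s)$ over $P$ is a bundle with fiber $Y$ and structure group $\Diff(Y,B;\s)$.

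\begin{theorem}\label{thm:main}
Let $(\cY,\s)$ be a family over a finite complex $P$. Counting holomorphic polygons in Heegaard diagrams for $\cY$ defines local systems
\[
CF^-(\cY,\s),\qquad CF^\infty(\cY,\s),\qquad CF^+(\cY,\s),\qquad \CFa(\cY,\s)
\]
over $P$, related by the usual exact triangles, whose fibers are the Heegaard Floer complexes of $(Y,\s)$ over $\Z$. Up to equivalence they are invariants of $(\cY,\s)$: they do not depend on the Heegaard splittings, the attaching circles, the almost complex structures, or any other choice. They are pulled back from local systems over $B\Diff(Y,B;\s)$.
\end{theorem}

There is no restriction on $Y$ or $\s$, and no completion is taken. We deduce the theorem from a version with totally twisted coefficients, Theorem~\ref{thm:precise}. The relative gradings and the action of $H_1(Y;\Z)/\mathrm{Tors}$ are carried along (Subsection~\ref{subsec:gradings}).

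The topological input is a parametrized Reidemeister--Singer theorem. In Section~\ref{sec:top} we define a countable poset $\cQ$ of Heegaard splittings with labelled handles, ordered by compression.

\begin{theorem}\label{thm:poset}
The nerve $|\cQ|$ is homotopy equivalent to $\coprod_Y B\Diff(Y,B)$, where $Y$ runs over the oriented diffeomorphism types.
\end{theorem}

The space of Heegaard surfaces of a fixed genus was studied by Johnson and McCullough \cite{JM}. Our proof of Theorem~\ref{thm:poset} combines the classical idea of stabilizing one spine by adding another with a microfibration argument of Galatius and Randal-Williams \cite{GRW}. It uses no classification of singularities.

A finite part of $\cQ$ can be drawn on a single surface, by filling each unused handle with a copy of its meridian. This adds $S^1\times S^2$ summands to $Y$, which twisted coefficients make invisible. The resulting tori are joined by top-degree Floer classes, and since there is no homology above the top degree, all higher homotopies exist. Top-degree classes are the mechanism of handleslide invariance in \cite{OS1}; for related uses of rigidity see \cite{HLS} and \cite{HL}. It then remains to add one handle at a time. We do this without gluing, by trapping all holomorphic polygons in a product neighborhood of Perutz's vanishing cycle \cite{P1}.

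Section~\ref{sec:top} contains the topology, and Section~\ref{sec:an} the analysis. The local systems are defined in Section~\ref{sec:def}, and shown to be independent of choices in Section~\ref{sec:inv}. Section~\ref{sec:concl} completes the proof of Theorem~\ref{thm:main}.

\subsection{On the scope of the theorem}
The proof does not use the naturality theorems of \cite{JTZ} or \cite{AM}. We check in Proposition~\ref{prop:compare} that, over $\F_2$, our monodromy is the mapping class group action of \cite{JTZ} on $\HFa$ for every $Y$, and on all four groups when $b_1(Y)=0$. We have not made this comparison in the remaining cases, nor compared our signs with those of \cite{AM}. We fix a ball rather than a point; a framing at the basepoint is also needed in the involutive theory \cite{HHSZ}. Finally, we do not treat the conjugation symmetry.

\section{Topological preliminaries}\label{sec:top}

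\subsection{Splittings}
Fix $z\in\partial B$, and disjoint closed disks $\Delta_e\subset\partial B-z$ for $e\in\N$, converging to a point outside all of them. In $\Delta_e$ fix two framed points, the \emph{feet} with label $e$. For a finite set $S\subset\N$, let $N_S$ be obtained from $B$ by attaching a one-handle at the feet of each $e\in S$. Put $\Sigma_S=\partial N_S$, and let $\mu_e$ be the belt circle of the $e$-th handle.

A \emph{splitting} is a pair $\tau=(S_\tau,H_\tau)$, where $|S_\tau|\ge 3$ and $H_\tau$ is a handlebody with boundary $\Sigma_{S_\tau}$, taken up to diffeomorphism relative to the boundary. It determines a manifold $Y_\tau=N_{S_\tau}\cup H_\tau$ containing $B$. Write $\sigma\ge\tau$ if $S_\sigma\supset S_\tau$ and $H_\tau$ is obtained from $H_\sigma$ by attaching two-handles along the $\mu_e$ with $e\in S_\sigma-S_\tau$. This defines the poset $\cQ$, which we regard as a category with arrows $\sigma\to\tau$. For an infinite set $I\subset \N$, a subscript $I$ will indicate that only labels in $I$ are used.

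\subsection{Tunnel systems}
Fix $Y$ and $I$, and put $Y^\circ=Y-\mathrm{int}\,B$ and $G=\Diff(Y,B)$. An \emph{arc system} with labels $S\subset I$ is a set of disjoint, framed, properly embedded arcs in $Y^\circ$, one for each $e\in S$, joining the feet with label $e$ and having fixed jets there. Arc systems with given labels form a Polish space in the $C^\infty$ topology. The exterior of such a system has boundary $\Sigma_S$. We call the system a \emph{tunnel system} if $|S|\geq 3$ and the exterior is a handlebody. These form a union of components $\Tun_S$.

A tunnel system $\Lambda$ \emph{absorbs} an arc system $T$ if the two are disjoint, have disjoint labels, and $T$ is boundary-parallel in the exterior of $\Lambda$. In that case $T'\sqcup\Lambda$ is a tunnel system for every $T'\subset T$.

\begin{lemma}\label{lem:generic}
There are pairwise disjoint arcs $(a_e)_{e\in I}$, with $a_e$ labelled by $e$, such that every arc system is absorbed by a finite set of the $a_e$.
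\end{lemma}

\begin{proof}
Given $T$, push it off itself along disjoint bands to get $T^+$. The exterior of the bands has connected boundary, so it becomes a handlebody after we drill out finitely many arcs with ends on $\partial B$. Let $\Lambda$ consist of these arcs and $T^+$, say $m\geq 3$ arcs in all. The exterior of $\Lambda$ is a handlebody, and the bands show that $T$ is boundary-parallel in it.

Choose a tubular neighborhood $\nu$ of $T$ which misses $\Lambda$ and the feet of all other labels. A diffeomorphism of $Y^\circ$ supported away from $\nu$ moves the ends of $\Lambda$ to the feet of any $m$ labels not used by $T$. Let $\mathcal U$ be the open set of systems isotopic to $T$ within $\nu$. We conclude that, for any $m$ unused labels, a non-empty open set of systems with those labels absorbs every member of $\mathcal U$.

Countably many such sets $\mathcal U$ cover all arc systems. Consider the Polish space of all sequences $(a_e)$, with the product topology. A basic open set constrains only finitely many labels. So, for each $\mathcal U$, the sequences containing a system which absorbs all of $\mathcal U$ include an open dense set. Disjointness of two given arcs is also an open dense condition. Now apply Baire's theorem.
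\end{proof}

Let $\Gamma$ be $0$ or $\Z$. A \emph{decoration} consists of principal $\Gamma^S$-coverings $D_S\to \Tun_S$, together with restriction maps $d\mapsto d|T'$, defined whenever $T'$ is a tunnel subsystem of the system under $d$. These must be continuous, transitive, and equivariant for the projections $\Gamma^S\to\Gamma^{S'}$. Let $\cP$ be the topological poset $\coprod_S D_S$, ordered by restriction.

\begin{prop}\label{prop:contractible}
The nerve of $\cP$ is weakly contractible.
\end{prop}

\begin{proof}
Suppose that $T$, $\Lambda$ and $T\sqcup\Lambda$ are tunnel systems. By equivariance, decorations of $T$ and $\Lambda$ are the restrictions of a unique decoration of $T\sqcup\Lambda$. We use this to decorate unions, and omit decorations from the notation.

Let $\cP^\delta$ be the discrete poset of decorated tunnel systems made of the arcs $a_e$. Call $\Lambda\in\cP^\delta$ \emph{complementary} to a chain $T_0\ge\dots\ge T_p$ in $\cP$ if it is disjoint from $T_0$, has disjoint labels, and each $T_i\sqcup\Lambda$ is a tunnel system. The poset of such $\Lambda$ is contractible. Indeed, given finitely many of them, $\Lambda_1,\dots,\Lambda_r$ with $r\geq0$, the union of $T_0$ and the $\Lambda_j$ is an arc system. Choose $\Lambda'\in\cP^\delta$ absorbing it. Then
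\[
\Lambda_j\le \Lambda_j\sqcup\Lambda'\ge\Lambda'
\]
contracts the $\Lambda_j$ within the poset. The same argument shows that $\cP^\delta$ is contractible.

Let $W_{p,q}\subset N_p\cP\times N_q\cP^\delta$ be the open set of pairs of chains $(T_\bullet,\Lambda_\bullet)$ in which every $\Lambda_j$ is complementary to $T_\bullet$. The realization of a semi-simplicial space which is degreewise open in the product of a Hausdorff space and a semi-simplicial set projects to the Hausdorff space by a Serre microfibration \cite[Proposition 2.8]{GRW}. A Serre microfibration with weakly contractible fibers is a weak equivalence \cite[Lemma 2.2]{We}. Hence $|W_{p,\bullet}|\to N_p\cP$ is a weak equivalence for each $p$, and so is the first projection from the diagonal of $W$ to the nerve of $\cP$. The relations $T_i\le T_i\sqcup\Lambda_i\ge\Lambda_i$ give a homotopy from this projection to the second one, which factors through the contractible nerve of $\cP^\delta$.
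\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poset}]
Take $\Gamma=0$, and let $\cQ_{I,Y}\subset\cQ_I$ consist of the splittings of $Y$. The $G$-orbits in $N_p\cP$ are the elements of $N_p\cQ_{I,Y}$. By isotopy extension, the stabilizer of a chain is homotopy equivalent to the group of diffeomorphisms, relative to the boundary, of the exterior of its largest member. For a handlebody this group is contractible, by Hatcher's theorems \cite{Ha1,Ha2}. So the map from the homotopy quotient $N_p\cP\hq G$ to $N_p\cQ_{I,Y}$ is a weak equivalence. Therefore $|\cQ_{I,Y}|\simeq|\cP|\hq G\simeq BG$.
\end{proof}

The proof also shows that $|\cQ_I|\to|\cQ|$ is a homotopy equivalence.

\subsection{Standard chains}
For a finite set $E\supset S_\tau$, let $H_\tau^E$ be the handlebody bounded by $\Sigma_E$ which is obtained from $H_\tau$ by adding one-handles with belt circles $\mu_e$, for $e\in E-S_\tau$. Then $N_E\cup H^E_\tau$ is the sum of $Y_\tau$ with one copy of $S^1\times S^2$ for each unused label.

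Let $\lambda$ and $\mu$ be circles in $T^2$ meeting once. A sequence of handlebodies $N,H_0,\dots,H_p$ with common boundary is a \emph{standard chain} if it is the connected sum of a \emph{base} of the form $(N',H',\dots,H')$ and of genus one sequences $(\mu,\lambda,\dots,\lambda,\mu,\dots,\mu)$. Either block after the initial $\mu$ may be empty.

\begin{lemma}\label{lem:standard}
If $\tau_0\ge\dots\ge\tau_p$, then $N_E,H^E_{\tau_0},\dots,H^E_{\tau_p}$ is a standard chain with base the splitting $\tau_p$. The genus one summands in which $H^E_{\tau_i}$ is given by $\mu$ account for the $S^1\times S^2$ summands of the labels in $E-S_{\tau_i}$.
\end{lemma}

\begin{proof}
Write $S_i=S_{\tau_i}$. The labels outside $S_0$ give summands $(\mu,\dots,\mu)$. Let $W$ be the compression body from $\Sigma_{S_0}$ to $\Sigma_{S_1}$ determined by the $\mu_e$ with $e\in S_0-S_1$. Then $H_{\tau_0}\cup W$ is a Heegaard splitting of the handlebody $H_{\tau_1}$. Every such splitting is a stabilization of the boundary-parallel one \cite{ST}. Hence $\Sigma_{S_0}$ is the sum of $\Sigma_{S_1}$ with tori, in which $H_{\tau_0}$ is given by $\lambda$ and $W$ by $\mu$. Each of the remaining handlebodies, including $N_{S_0}$, is the union of $W$ with the corresponding handlebody for $\Sigma_{S_1}$. Now use induction on $p$.
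\end{proof}

We refer to \emph{standard circles} for such a chain when the attaching circles respect the connected sum, all sums are formed in the region of $z$, and repeated curves are replaced by small Hamiltonian translates.

\subsection{Lifts and $\SpinC$ structures}\label{subsec:lifts}
Let $M=\Sym^{|E|}(\Sigma_E)$. Attaching circles $\beta$ for a handlebody $H$, always chosen to miss $z$, give a torus $\T_\beta\subset M$. Its lifts to the universal cover $\widetilde M$ are Euclidean spaces, and they form a torsor over $H_1(H)$. Lifts of two tori determine a homotopy class of paths between the tori. Using $z$, this gives a $\SpinC$ structure on the three-manifold which the tori present \cite[Section 2.6]{OS1}.

Two handlebodies $H_i,H_j$ in a standard chain present a sum of copies of $S^1\times S^2$. We say that lifts of their tori are \emph{matched} if they determine the $\SpinC$ structure with $c_1=0$. For two sets of circles bounding the same handlebody, matching is a bijection, and we use it to identify their lifts.

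For standard circles, a lift is a product of lifts in the summands. Lifts of $\lambda$ and $\mu$ are always matched. Lifts of two translates are matched exactly when they are close, meaning that the small isotopy lifts to one between them. In particular, matching is transitive along a standard chain.

Base the cover at a point of $\prod_e\mu_e$, using one fixed point on each $\mu_e$. This singles out a lift $\widetilde\T_\alpha$ for any circles $\alpha$ for $N_E$. Its stabilizer is the group $\Z^E$ spanned by the $\mu_e$. Define $X(\tau)$ to be the set of lifts of the torus of $H^E_\tau$ which, together with $\widetilde\T_\alpha$, determine a $\SpinC$ structure with $c_1=0$ on the added $S^1\times S^2$ summands. For standard circles, these are the lifts which are close to $\widetilde\T_\alpha$ in the corresponding genus one summands.

Thus $X(\tau)$ is a torsor over $H_1(H_\tau)$, on which $\Z^E$ acts through $\Z^{S_\tau}$. Each $x\in X(\tau)$ determines $\s(x)\in\SpinC(Y_\tau)$. Multiplying by a translate of $\mu_e$ identifies the sets $X(\tau)$ defined with $E$ and with $E\cup\{e\}$, compatibly with matching, so we need not record $E$.

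\begin{lemma}\label{lem:lifts}
Let $\rho\geq\sigma\ge\tau$.
\begin{enumerate}
\item Each $x\in X(\sigma)$ is matched with a unique $x|\tau\in X(\tau)$. This restriction is transitive, is equivariant for $H_1(H_\sigma)\to H_1(H_\tau)$, and preserves $\s(x)$.
\item For $x\in X(\rho)$, the only lift of the torus of $H^E_\sigma$ matched with both $x$ and $x|\tau$ is $x|\sigma$.
\item The action groupoid $X(\tau)\hq\Z^{S_\tau}$ has set of components $\SpinC(Y_\tau)$ and automorphism groups $H^1(Y_\tau)$. Restriction induces equivalences of these groupoids.
\end{enumerate}
\end{lemma}

\begin{proof}
Use standard circles. In (1), the lift $x|\tau$ must be close to $x$ in the summands where the curves agree, and close to $\widetilde\T_\alpha$ in those where $\lambda$ changes to $\mu$. These conditions determine it, and the other assertions follow. In (2), the middle curve of each summand agrees with one of the outer two, so its lift is determined. For (3), the map $\Z^{S_\tau}\to H_1(H_\tau)$ has kernel $H_2(Y_\tau)\cong H^1(Y_\tau)$ and cokernel $H_1(Y_\tau)$, and restriction induces the identity on both.
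\end{proof}

We use three categories whose objects are the pairs $(\tau,x)$ with $x\in X(\tau)$. In each, an arrow $(\sigma,y)\to(\tau,x)$ requires $\sigma\ge\tau$, and is an element $a$ with $a\cdot(y|\tau)=x$.
\begin{itemize}
\item In $\cR$ we take $a=0$, so that $\cR$ is a poset.
\item In $\cR^F$, for a finite set $F\subset\N$, we take $a\in\Z^F$.
\item In $\cX$ we take $a\in\Z^{S_\tau}$.
\end{itemize}
There are functors $\cR\subset\cR^F\to\cX\to\cQ$, the middle one retaining the coordinates of $a$ in $S_\tau$. By Lemma~\ref{lem:lifts}(3) and Quillen's Theorem B, the homotopy fiber of $|\cX|\to|\cQ|$ over $Y$ is $\SpinC(Y)\times K(H^1(Y),1)$. So the component of $|\cX|$ belonging to $(Y,\s)$ is a fibration
\begin{equation}\label{eq:fibration}
K(H^1(Y),1)\longrightarrow |\cX|_{Y,\s}\stackrel{q}{\longrightarrow}B\Diff(Y,B;\s).
\end{equation}

\begin{prop}\label{prop:RX}
The maps $|\cR|\to|\cX|$ and $|\cR^F_I|\to|\cR^F|$ are homotopy equivalences.
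\end{prop}

\begin{proof}
We first show that $|\cR_I|\to|\cX_I|$ is an equivalence. Let $\cP$ be the undecorated poset of tunnel systems in $Y^\circ$. Pull back $\cR_I$ and $\cX_I$ along $\cP\to\cQ_I$ to get $\cR_\cP$ and $\cX_\cP$. As in the proof of Theorem~\ref{thm:poset}, the original nerves are the homotopy quotients of the new ones by $G$. So it suffices to treat $|\cR_\cP|\to|\cX_\cP|$.

Since $|\cP|$ is weakly contractible, the inclusion of the groupoid $X(T)\hq\Z^S$ over any $T\in\Tun_S$ into $|\cX_\cP|$ is a weak equivalence. Take the universal cover of a component of $|\cX_\cP|$; it is weakly contractible. Let $D(T)$ be the union of its fibers over the objects $(T,x)$. The arrows over $T$ give an action of $\Z^S$ on $D(T)$, with contractible homotopy quotient, so this action is free and transitive. The arrows of $\cR_\cP$ give equivariant restriction maps. Hence $D$ is a decoration with $\Gamma=\Z$, and its nerve is the pullback of the universal cover to $|\cR_\cP|$. By Proposition~\ref{prop:contractible} this pullback is weakly contractible, which proves the claim.

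Now $|\cX_I|\to|\cX|$ is an equivalence on base and fiber, so $|\cR_I|\to|\cR|$ is an equivalence. Taking homotopy quotients by $\Z^F$ gives the second statement.
\end{proof}

\section{Analytical aspects}\label{sec:an}

\subsection{Polygons}\label{subsec:polygons}
Let $\alpha,\beta_0,\dots,\beta_p$ be circles in general position for a standard chain, on a surface $\Sigma$ of genus $n\ge3$. Fix matched lifts $x_0,\dots,x_p$ of the $\T_{\beta_i}$. By a \emph{periodic domain} we mean any two-chain whose boundary is a sum of the circles.

Inspecting the summands of a standard chain shows that every periodic domain is a sum of periodic domains of the pairs $(\alpha,\beta_0)$, $(\beta_i,\beta_{i+1})$ and $(\alpha,\beta_p)$. Hence the Maslov index is a linear function of periodic domains, given by \cite[Theorem 4.9]{OS1}. The diagram is \emph{admissible} if every non-zero, non-negative periodic domain has positive index. This is the strong admissibility of \cite{OS1}. It leaves finitely many non-negative domains with given corners and index \cite[Lemma 4.14]{OS1}. By the argument of \cite[Lemma 5.4]{OS1}, a new set of circles can be added to finitely many admissible diagrams at once, keeping them admissible, after it is wound enough times.

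For $w\in\Sigma$, let $\delta_w\subset M=\Sym^n(\Sigma)$ be the divisor of tuples containing $w$, and let $n_w$ denote intersection number with it. A \emph{Floer datum} consists of:
\begin{itemize}
\item a complex structure $j$ on $\Sigma$, and a symplectic form $\omega$ on $M$ which tames $\Sym^n(j)$ and makes the tori Lagrangian;
\item finitely many marked points off the circles, including $z$;
\item generic families of $\omega$-tame almost complex structures preserving $\delta_w$ for each marked $w$, parametrized by polygons and consistent under their degenerations, as in \cite[Section 9]{Se}.
\end{itemize}
We require $\omega$ to be bounded on the classes of polygons with given corners and index for which $n_w\ge0$ at all marked points. This is automatic if the diagram is admissible and every region is marked. Suitable forms $\omega$ exist by \cite[Proposition 1.1 and Section 7]{P2}.

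The group $\pi_2(M)$ is generated by a sphere of positive area with $c_1=n_z=1$, and the tori are $\pi_1$-injective \cite[Section 2]{OS1}. So every sphere or disk bubble carries index at least two. The count of index two disks is zero \cite[Theorem 3.15]{OS1}. The usual monotone theory therefore gives operations $m_r$ satisfying the $A_\infty$ relations, where a polygon is weighted by $U^{n_z}$. For signs, we orient each torus and give it the Lie group spin structure, following \cite{AM}.

Let $C(\beta_i,\beta_j)$ be the summand with $c_1=0$ of the Floer complex, a free $\Z[U]$-module. By transitivity of matching, these summands are closed under the $m_r$. Let $C(\alpha,x_i)$ be freely generated over $\Z[U]$ by $\widetilde\T_\alpha\cap x_i$. This is the totally twisted complex $\underline{CF}^-$ of $(\alpha,\beta_i)$, in the $\SpinC$ structure determined by $x_i$. The operations
\[
m_{r+1}\colon C(\alpha,x_0)\otimes C(\beta_0,\beta_1)\otimes\dots\otimes C(\beta_{r-1},\beta_r)\longrightarrow C(\alpha,x_r)
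\]
count the polygons which lift with boundary on $\widetilde\T_\alpha,x_0,\dots,x_r$. They commute with the deck transformations preserving $\widetilde\T_\alpha$. For $x_i=x_0|\tau_i$ they satisfy the $A_\infty$-module relations. Indeed, by Lemma~\ref{lem:lifts}(2), a polygon among the $\beta$ tori whose outer sides lift to $x_i$ and $x_j$ has its other sides on the prescribed lifts.

Any two Floer data give equivalent structures. With $\omega$ and the marked points fixed, continuation gives an $A_\infty$ equivalence \cite[Section 10]{Se}, which commutes with deck transformations. In this way we can pass to almost complex structures which preserve the divisors of a point in every region and are close to $\Sym^n(j)$. These are tamed by any other allowed form, and the counts do not involve the form. Finally, $j$ can be varied in small steps, as in \cite[Section 6]{OS1}.

\begin{lemma}\label{lem:top}
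The highest non-zero homology group of $C(\beta_i,\beta_j)$ is infinite cyclic. Place it in degree zero, and let $\Theta_{ij}$ be a generator. Then $m_r$ has degree $r-2$, and $\Theta_{ij}\Theta_{jk}=\pm\Theta_{ik}$. If $\beta_i$ and $\beta_j$ bound the same handlebody, multiplication by $\Theta_{ij}$ is a quasi-isomorphism. The same holds for two sets of circles $\alpha$.
\end{lemma}

\begin{proof}
Two sets of circles for one handlebody are related by isotopies and handleslides missing $z$ \cite[Proposition 7.1]{OS1}. In this case the assertions about $\Theta$ are those of handleslide invariance \cite[Section 9]{OS1}, established over $\Z$ for the Lie group structures in \cite[Section 4]{AM}. That argument uses only associativity and small triangles, and applies equally to lifts.

So in general we may compute with standard circles. At $U=0$, the complexes and triangle counts are then tensor products over the summands. The pair $(\lambda,\mu)$ has one generator, and the top generator of a pair of translates acts as the unit. This proves the assertions about $\Theta$ at $U=0$. Since $U$ has degree $-2$, the filtration by powers of $U$ shows that the top homology is the same over $\Z[U]$. The product formula shows that $m_2$ has degree zero. The degree of $m_r$ follows, since each class of polygons is obtained by splicing triangles.
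\end{proof}

\begin{lemma}\label{lem:infty}
The homology of $C(\alpha,x)[U^{-1}]$ is free of rank one over $\Z[U,U^{-1}]$.
\end{lemma}

\begin{proof}
For a torsion $\SpinC$ structure this is \cite[Theorem 10.12]{OS2}. The orientation system does not matter, since changing it only twists the deck action by signs. In general, replacing $z$ by another point $z'$ rescales the generators of $C(\alpha,x)[U^{-1}]$ by powers of $U$, because the lifts are simply connected. It does not affect admissibility. By pushing fingers of the $\alpha$ circles across $z'$, and then winding, we can arrange that the $\SpinC$ structure defined by $z'$ is torsion \cite[Lemma 2.19]{OS1}.
\end{proof}

\subsection{A product neighborhood}
Let $\D\subset\Sigma$ be a closed disk which contains $z$ in its interior and misses the circles and the other marked points. Attach a one-handle with belt circle $\mu$ at two points $p_1,p_2$ in the interior of $\D$. Call the resulting surface $\Sigma'$, and let $\D'\subset\Sigma'$ be the part replacing $\D$. Put $M'=\Sym^{n+1}(\Sigma')$.

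\begin{prop}\label{prop:nbhd}
There are a complex structure on $\Sigma'$, symplectic forms on $M$ and $M'$ taming the symmetric complex structures, an annular neighborhood $A$ of $\mu$ with an area form, and a symplectic embedding $\iota\colon M\times A\to M'$, with the following properties.
\begin{enumerate}
\item $\iota(m,a)=m+a$ for $m\in\Sym^n(\Sigma-\D)$.
\item $\iota^{-1}(\delta_w)=\delta_w\times A$ for each marked point $w$.
\item For each of our tori $\T$ and each circle $c\subset\D'$, both $\T$ and $\T\times c$ are Lagrangian, and $\iota^{-1}(\T\times c)=\T\times(c\cap A)$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $p_1$ with $p_2$, and smooth the node by the equation $xy=t$. This gives a family of curves $\cC$ over a small disk, which is a product outside $\D$. Let $\cM$ be its relative Hilbert scheme of $n+1$ points. We recall the following from \cite{DS}, \cite{Ran} and \cite[Section 3]{P1}. The space $\cM$ is smooth, its fibers over $t\ne0$ are symmetric products, and the critical locus $Z$ of $t$ is $M=\Sym^n(\Sigma)$. Near $Z$, the part of a subscheme supported near the node has ideal
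\[
\big(xP(x)-uQ(y),\ yQ(y)-vP(x)\big),\qquad t=uv,
\]
with $P$ and $Q$ monic. Here $u$, $v$ and the coefficients of $P$ and $Q$ are local coordinates, and $Z=\{u=v=0\}$.

\emph{Coordinates.} Over $\Sym^n(\Sigma-\D)\subset Z$ we have the product chart, in which $(u,v)=(x,y)$. Along $Z$, the conormal vector $dx$ extends meromorphically as $(Q(0)/P(0))\,du$, with divisor $\delta_{p_2}-\delta_{p_1}$. As $p_1$ and $p_2$ are joined by an arc in $\D$, it also extends smoothly and without zeros. So there are smooth functions $u,v$ near $Z$, locally non-vanishing multiples of those above, which satisfy $t=uv$ and agree with $x,y$ in the product chart.

The divisors of the marked points meet each other and $Z$ transversely. By patching local choices, we get a complex normal bundle to $Z$ tangent to these divisors, and a connection for which they are totally geodesic, both standard in the product chart. The exponential map then gives a retraction $r$ onto $Z$ with $r^{-1}(\delta_w)=\delta_w$. The map $(r,u,v)$ identifies a neighborhood of $Z$ with one of $M\times 0$ in $M\times\C^2$. Its derivative is complex linear along $Z$.

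\emph{A K\"ahler form.} Choose a K\"ahler form on $\cC$ which, outside $\D$, is the sum of an area form on $\Sigma$ and a multiple of $i\,dt\wedge d\bar t$. On the Hilbert scheme of the complex surface $\cC$, it induces a product form on the locus of reduced subschemes. This extends to a positive current with continuous local potentials. The negative of the exceptional divisor is relatively ample over $\Sym^{n+1}(\cC)$. So, after shrinking the base, we can make the current strictly positive by adding a small curvature form supported near that divisor. Richberg's regularization \cite{Ri} then makes it smooth, again changing it only near the divisor; compare \cite{Va} and \cite[Section 7]{P2}.

Restrict to $\cM$. We obtain a K\"ahler form $\Omega$ which, near each set $\T\times\cC|_{\D}$, is the sum of the product form on $\Sym^n(\Sigma-\D)$ and a K\"ahler form $\kappa$ on $\cC|_\D$.

\emph{Interpolation.} Put $\omega=\Omega|_Z$, and $\Omega_0=r^*\omega+(u,v)^*\kappa$. This form is tame along $Z$, hence near $Z$. Write $\varrho=|(u,v)|$. The radial homotopy in $(u,v)$ gives $\Omega-\Omega_0=d\eta$, where $|\eta|=O(\varrho)$ and $\eta=0$ over a neighborhood of the tori. Choose a cutoff function $\chi(\varrho)$, equal to $0$ near $Z$ and to $1$ outside a small neighborhood, with $\varrho|d\chi|$ small. Then
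\[
\Omega'=\Omega_0+d(\chi\eta)=(1-\chi)\Omega_0+\chi\Omega+d\chi\wedge\eta
\]
is closed and tame. It equals $\Omega_0$ for $\varrho$ less than some $\varrho_0$, and it equals $\Omega$ near each $\T\times\cC|_\D$.

Take $M'$ to be the fiber over a small $t\neq0$, with the restriction of $\Omega'$, and take $A=\{uv=t,\ \varrho<\varrho_0\}$. The inverse of $(r,u,v)$ is the required embedding.
\end{proof}

\subsection{Polygons in the product neighborhood}
Choose smaller annuli $A''\Subset A'\Subset A$ around $\mu$. Let $\mu_\alpha,\mu_0,\mu_1,\dots$ be Hamiltonian translates of $\mu$ in $A''$, any two of which meet in two points. Write $\theta^+$ for the point of higher degree and $\theta^-$ for the other. Put $\alpha'=\alpha\cup\mu_\alpha$ and $\beta_i'=\beta_i\cup\mu_i$. Let $x_i'$ be the product of $x_i$ with the lift of $\mu_i$ close to that of $\mu_\alpha$. With $h$ denoting the deck transformation along $\mu$, define
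\[
\pi\colon C(\alpha',x_i')\longrightarrow C(\alpha,x_i),\qquad \pi(y\times h^k\theta^-)=y,\quad \pi(y\times h^k\theta^+)=0 .
\]
Let $\lambda\subset\D'-z$ be a circle which crosses $A$ in one arc and meets each translate once.

\begin{prop}\label{prop:product}
There are Floer data on $M$ and $M'$ for which the following hold.
\begin{enumerate}
\item The maps $C(\beta_i,\beta_j)\to C(\beta_i',\beta_j')$ given by $b\mapsto b\times\theta^+$ commute with all the $m_r$.
\item The map $\pi$ is a quasi-isomorphism, and
\[
\pi\, m_{r+1}(y,b_1\times\theta^+,\dots,b_r\times\theta^+)=m_{r+1}(\pi y,b_1,\dots,b_r).
\]
\item For the triple $(\alpha',\beta_0\cup\lambda,\beta_1')$, the two input complexes are identified with those of $(\alpha,\beta_0,\beta_1)$, and $\pi\circ m_2$ is identified with $\pm m_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Mark a point in every region of the diagram on $\Sigma$. On $M\times A'$ use product structures $J\times j_A$, where $J$ is a Floer datum on $M$ and $j_A$ is a family of complex structures on $A$, fixed outside $A''$. Extend these over $M'$, keeping them tame and preserving the marked divisors.

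The only unmarked regions of $\Sigma'$ lie between translates of $\mu$. The periodic domains supported there have area and index zero. So admissibility on $\Sigma$ bounds the area, and we have a Floer datum.

\emph{Every holomorphic polygon $\phi$ lies in $M\times A'$.} Take $a\in A'-\overline{A''}$, not on $\lambda$. Then $M\times\{a\}$ is a closed, pseudo-holomorphic hypersurface in $M'$, disjoint from the tori. We claim that $\phi$ has intersection number zero with it.

In case (3), the side of $\phi$ on $\T_{\beta_0}\times\lambda$ does not wind around $\lambda$, since $\partial\phi$ is null-homologous. So in every case we can homotope the boundary of $\phi$, within the tori, into $M\times A''$. The map $\pi_1(M\times A'')\to\pi_1(M')$ is the inclusion $H_1(\Sigma)\oplus\Z\mu\subset H_1(\Sigma')$. Hence $\phi$ can be capped off in $M\times A''$ to form a sphere. But $\pi_2(M')$ is generated by any sphere with $n_z=1$, and there is one in $M\times\{a'\}$ for $a'\neq a$. This proves the claim.

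By positivity of intersections, $\phi$ misses $M\times\{a\}$ for a dense set of $a$ in $A'-\overline{A''}$. The corners of $\phi$ lie in $M\times A''$. If $\phi$ left $M\times\overline{A''}$, its $A$-component would be a non-constant holomorphic function to that collar on some open set. The open mapping theorem rules this out.

\emph{The count.} Thus $\phi$ is a pair $(\phi_M,\phi_A)$ of polygons with the same domain. For generic $J$ and $j_A$, the moduli spaces in the two factors, and their fiber product over the space of domains, are regular. We use product orientations, and orient $\mu_\alpha$ opposite to the other translates, so that $\theta^-$ is even for the pairs $(\mu_\alpha,\mu_i)$.

A rigid strip is constant in one factor, so the complexes are tensor products. In $A$ we have $\partial\theta^+=0$ for $(\mu_i,\mu_j)$, and $\partial\theta^+=(1-h)\theta^-$, up to a unit, for the lifts of $(\mu_\alpha,\mu_i)$. Hence $\pi$ is a quasi-isomorphism.

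Now let $\phi$ be rigid with at least three corners. Then $\phi_M$ is non-constant and regular in its family. So the index of $\phi_A$, computed with its domain fixed, is at most zero. This index is the sum of the degrees of the inputs minus that of the output, where $\theta^+$ and $\theta^-$ have degrees $0$ and $-1$.

In (1), it follows that the output is $\theta^+$. In (2), only the output $\theta^-$ matters, and it forces the first input to be $\theta^-$. In both cases the index is zero and $\phi_M$ is rigid. The signed number of polygons $\phi_A$ with a given domain is independent of the domain, because the untwisted differentials in $A$ vanish. Degenerating the domain into triangles shows that this number is one, since $\theta^+$ acts as the unit. This proves (1) and (2).

In (3), the arc $\lambda\cap A$ meets each translate once, so the strips in $A$ are constant. There is exactly one triangle in $A$, and its output is $\theta^-$.
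\end{proof}

\section{Definition of the local systems}\label{sec:def}

A \emph{Heegaard family} is a functor from a finite poset $K$ to some $\cR^F$. Write $(\tau_k,x_k)$ for its objects, and $a_{kl}\in\Z^F$ for its arrows, where $k<l$. Choose a finite set $E$ containing $F$ and every $S_{\tau_k}$. Choose circles $\alpha$ for $N_E$ and $\beta_k$ for $H^E_{\tau_k}$, in general position, so that the diagram of each chain in $K$ is admissible. Choose a Floer datum, and put
\[
V(k)=C(\alpha,x_k).
\]

\begin{lemma}\label{lem:edge}
For $k<l$, the map $V(k)\to V(l)$ given by $y\mapsto a_{kl}\,m_2(y,\Theta_{kl})$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:top} and associativity, we may change the attaching circles at will, and we may factor $\Theta_{kl}$ through intermediate handlebodies of a standard chain. By Lemma~\ref{lem:standard}, it is then enough to change $\lambda$ to $\mu$ in a single summand. The remaining surface has genus at least three, and on it the two sets of circles bound the same handlebody. Now apply Proposition~\ref{prop:product}(2) and (3), and Lemma~\ref{lem:top}.
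\end{proof}

We next fix signs. By Lemma~\ref{lem:infty}, we can choose a generator $u_k$ of the homology of $V(k)[U^{-1}]$. Orient $\T_{\beta_k}$ so that $u_k$ is even. By Lemma~\ref{lem:edge}, there is a unique sign for $\Theta_{kl}$ such that the map in that lemma sends
\begin{equation}\label{eq:sign}
u_k\longmapsto U^{j_{kl}}u_l
\end{equation}
for some integer $j_{kl}$. Then $\Theta_{kl}$ is even. Moreover $\Theta_{kl}\Theta_{lm}=\Theta_{km}$, since the two sides agree up to sign and act in the same way on $u_k$.

For a chain $c=(k_0<\dots<k_p)$, a \emph{subdivision} is a list of consecutive subchains $c_1,\dots,c_r$ of positive length which cover $c$ and overlap only in their endpoints.

\begin{lemma}\label{lem:MC}
There are elements $\Theta_c\in C(\beta_{k_0},\beta_{k_p})$ of degree $p-1$, representing $\Theta_{k_0k_1}$ when $p=1$, which satisfy
\begin{equation}\label{eq:MC}
\sum_{0<i<p}\pm\,\Theta_{c-k_i}+\sum_{r\geq 1}\ \sum_{c_1,\dots,c_r}\pm\, m_r(\Theta_{c_1},\dots,\Theta_{c_r})=0 .
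\end{equation}
Here the inner sum is over subdivisions, and the signs are those in the definition of an $A_\infty$-functor from $K$. Any solution on a subcomplex of the nerve of $K$ extends.
\end{lemma}

\begin{proof}
Use induction on $p$. Equation~\eqref{eq:MC} prescribes $m_1(\Theta_c)$. By the $A_\infty$ relations and the equations for shorter chains, the prescribed element is a cycle of degree $p-2$. For $p=2$ it is a boundary by our choice of signs. For $p>2$ it is a boundary by Lemma~\ref{lem:top}.
\end{proof}

Define $f_c\colon V(k_0)\to V(k_p)$ by
\begin{equation}\label{eq:fc}
f_c(y)=a_{k_0k_p}\sum_{r\geq1}\ \sum_{c_1,\dots,c_r}\pm\, m_{r+1}(y,\Theta_{c_1},\dots,\Theta_{c_r}),
\end{equation}
where the polygons are counted on the lifts $x_{k_0}|\tau_{k_i}$. This is the pullback of an $A_\infty$-module along an $A_\infty$-functor, twisted by deck transformations which commute with all the operations. So the module relations and \eqref{eq:MC} give
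\[
[\partial,f_c]=\sum_{0<i<p}\big(\pm f_{c-k_i}\pm f_{(k_i,\dots,k_p)}\circ f_{(k_0,\dots,k_i)}\big).
\]
These are the equations of a map from the nerve of $K$ to the differential graded nerve of chain complexes \cite[Section 1.3.1]{Lu}, \cite{Fa}. By Lemma~\ref{lem:edge}, it sends edges to quasi-isomorphisms. It therefore defines a local system $V_K$ over $|K|$.

\section{Independence of choices}\label{sec:inv}

\subsection{Attaching circles}

\begin{prop}\label{prop:indep}
For fixed $E$, the local system $V_K$ is independent of the other choices, up to equivalence. If $g\colon K'\to K$ is a map of finite posets, then $V_{K'}\simeq g^*V_K$.
\end{prop}

\begin{proof}
A change of Floer datum gives an $A_\infty$ equivalence. It carries the $\Theta_c$ and $u_k$ to new such choices, and induces an equivalence of local systems.

Next fix $\alpha$, and take two choices of the $\beta_k$, $u_k$ and $\Theta_c$. By winding, there is a third set of circles which is admissible together with either one, as a diagram over $K\times\{0<1\}$. So we may assume that the two choices form the ends of such a diagram. By Lemma~\ref{lem:MC}, the $\Theta_c$ extend over it. The resulting local system over $|K|\times[0,1]$ is an equivalence between its ends.

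To compare $\alpha$ and $\alpha'$, we may similarly assume that all the diagrams $(\alpha',\alpha,\beta_{k_0},\dots,\beta_{k_p})$ are admissible. Insert a cycle representing the top generator of $C(\alpha',\alpha)$ as an additional first input in \eqref{eq:fc}. This defines a morphism between the two local systems, provided that we transport the $u_k$ along it. It is an equivalence by Lemma~\ref{lem:top}.

For the last statement, order $K'\sqcup K$ by adding the relations $k'<k$ whenever $g(k')\le k$. This poset is the mapping cylinder of $g$, and it carries a Heegaard family. The associated local system restricts to both $V_{K'}$ and $V_K$.
\end{proof}

After subdivision, any map from a finite complex to $|\cR^F|$, and any homotopy between two such maps, is represented by a functor from a finite poset.

\subsection{Stabilization}

\begin{prop}\label{prop:stab}
Suppose that $e\in E$ lies in none of the $S_{\tau_k}$. Then $V_K$ is equivalent to the local system computed on $\Sigma_{E-e}$, for the family obtained by deleting the $e$-th coordinate from every $a_{kl}$.
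\end{prop}

\begin{proof}
On $\Sigma_{E-e}$, choose circles which miss a disk $\D$ containing $z$ and $\Delta_e$. On $\Sigma_E$, add a translate of $\mu_e$ to each set of circles, and use the Floer data of Proposition~\ref{prop:product}. By part (1) of that proposition, the elements $\Theta_c\times\theta^+$ satisfy \eqref{eq:MC}. By part (2), $\pi$ is a quasi-isomorphism which commutes with the polygon counts in \eqref{eq:fc}. It carries the deck transformation along $\mu_e$ to the identity, and it commutes with the others. Transporting the $u_k$ along $\pi$ shows that the $\Theta_{kl}\times\theta^+$ have the signs required by \eqref{eq:sign}. So $\pi$ is an equivalence of local systems.
\end{proof}

In particular $V_K$ does not depend on $E$. Thus any map from a finite complex $P$ to $|\cR^F|$ determines a local system $V_P$, which up to equivalence depends only on the homotopy class of the map.

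\begin{prop}\label{prop:descent}
Up to equivalence, $V_P$ depends only on the homotopy class of the composite $P\to|\cR^F|\to|\cX|$.
\end{prop}

\begin{proof}
Choose $e\in F$, and put $I=\N-\{e\}$. By Proposition~\ref{prop:RX}, we can homotope the map into $|\cR^F_I|$. There, deleting the $e$-th coordinate from every arrow does not change the composite to $|\cX|$. By Proposition~\ref{prop:stab}, it does not change $V_P$ either. After $|F|$ such steps the map lands in $|\cR|$. Since $|\cR|\to|\cX|$ is a homotopy equivalence, the homotopy class of this last map is determined by the composite.
\end{proof}

\section{Conclusion: invariance in families}\label{sec:concl}

The totally twisted complex $\underline{CF}^-(Y,\s)$ is free over $\Z[U]\otimes\Z[H^1(Y)]$. We normalize the action of $H^1(Y)$ by signs, so that it acts on $\underline{HF}^\infty(Y,\s)$ by powers of $U$ with coefficient $+1$. This specifies the orientation system for $CF^-(Y,\s)$. When $\s$ is torsion, it is the canonical system of \cite[Theorem 10.12]{OS2}.

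\begin{theorem}\label{thm:precise}
There is a local system $V$ over $|\cX|$ with the following properties.
\begin{enumerate}
\item For every Heegaard family $K$, the local system $V_K$ is equivalent to the pullback of $V$.
\item The restriction of $V$ to the fiber of \eqref{eq:fibration} is $\underline{CF}^-(Y,\s)$, with its action of $H^1(Y)$.
\end{enumerate}
Property (1) determines the pullback of $V$ to any finite complex, up to equivalence. It determines $V$ on all of $|\cX|_{Y,\s}$ if the orbit of $\s$ under $\Diff(Y,B)$ is finite, as happens when $\s$ is torsion.
\end{theorem}

\begin{proof}
Exhaust the countable poset $\cR$ by finite subposets $K_1\subset K_2\subset\cdots$. By Section~\ref{sec:inv}, $V_{K_{i+1}}$ restricts to a local system equivalent to $V_{K_i}$. Choosing such equivalences gives a local system over the mapping telescope, hence over $|\cR|\simeq|\cX|$. It satisfies (1) by Proposition~\ref{prop:descent}.

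For (2), fix $(\tau,x)$ with $\s(x)=\s$, and put $S=S_\tau$. The automorphism group of $(\tau,x)$ in $\cR^S$ is $H^1(Y)$, and its classifying space maps by an equivalence to the fiber of \eqref{eq:fibration}. Represent this torus by a Heegaard family $K$, and compute with $E=S$. All the $\beta_k$ bound $H_\tau$. Choose one more set of circles $\beta_*$ for $H_\tau$. The complex $C_*$ defined by $\alpha$, $\beta_*$ and $x$ is $\underline{CF}^-(Y,\s)$. Let $\epsilon(a)$ be the sign with which a deck transformation $a\in H^1(Y)$ acts on the homology of $C_*[U^{-1}]$.

Fix a generator $u_*$ of that homology, and choose top classes $\Theta_{k*}$ taking $u_k$ to $u_*$ up to a power of $U$. Replace $\Theta_c$ by $\epsilon(a_{k_0k_p})\Theta_c$, and $a_{kl}$ by $\epsilon(a_{kl})a_{kl}$. This changes neither \eqref{eq:MC} nor the maps $f_c$, and now $\Theta_{kl}\Theta_{l*}=\Theta_{k*}$. By the argument of Lemma~\ref{lem:MC}, the $\Theta_c$ extend over the cone $K\cup\{*\}$. The polygons whose last side lies on $\T_{\beta_*}$ then give an equivalence from $V_K$ to the strict diagram with all objects $C_*$ and arrows $\epsilon(a_{kl})a_{kl}$. This is (2).

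Every map from a finite complex to $|\cX|$ is homotopic to one given by a Heegaard family, so (1) determines the pullbacks. Boyd, Bregman and Steinebrunner prove that $B\Diff(Y,B)$ has the homotopy type of a finite complex \cite[Theorem 6.1]{BBS}. If $\s$ has finite orbit, the same is then true of $|\cX|_{Y,\s}$, by \eqref{eq:fibration}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $CF^-$ be the local system over $B\Diff(Y,B;\s)$ obtained by taking the homotopy colimit of $V$ along the fibers of $q$. By Theorem~\ref{thm:precise}(2), its fiber is
\[
\underline{CF}^-(Y,\s)\otimes^{L}_{\Z[H^1(Y)]}\Z\simeq CF^-(Y,\s).
\]
Here the derived and ordinary tensor products agree, since the twisted complex is free and $\Z$ has a finite free resolution. Define $CF^\infty$ by inverting $U$, define $CF^+$ as the cone of $CF^-\to CF^\infty$, and define $\CFa$ as the cone of $U$ on $CF^-$.

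For a family over a finite complex $P$, pull these back along the classifying map. The pullback of \eqref{eq:fibration} to $P$ has the homotopy type of a finite complex, so it is represented by a Heegaard family $K$. Then $CF^-(\cY,\s)$ is the fiberwise homotopy colimit of $V_K$. It is therefore computed by the polygon counts \eqref{eq:fc}, and it is independent of all choices by Section~\ref{sec:inv}.
\end{proof}

\subsection{Gradings and the homology action}\label{subsec:gradings}
Since the lifts of the tori are simply connected, each $V(k)$ is relatively $\Z$-graded, and all the maps above are homogeneous. Put $u_k$ in degree zero. Then $f_c$ has degree $p-1-2j_{k_0k_p}$, where $j$ is the cocycle in \eqref{eq:sign}. So $V$ is $\Z$-graded over the cover defined by $j$.

On the fiber of \eqref{eq:fibration}, $2j$ is evaluation on $\pm c_1(\s)$. This gives $CF^-$ its usual relative grading modulo the divisibility of $c_1(\s)$. If $\s$ is torsion, the twisted homology at $U=0$ is non-zero and bounded in degree, so no loop can shift it. Then $j$ is a coboundary, and the local systems are $\Z$-graded.

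The cohomology of the fiber of $q$ is $\Lambda^*(H_1(Y;\Z)/\mathrm{Tors})$. It acts on the homology of each of the four local systems by cap product, compatibly with monodromy. A class of degree one acts by weighting each strip with its value on the corresponding deck transformation. Up to sign, this is the action defined in \cite[Section 4]{OS1}.

\subsection{Comparison with first-order naturality}

\begin{prop}\label{prop:compare}
Over $\F_2$, the monodromy action of $\pi_0\Diff(Y,B;\s)$ is the action of \cite{JTZ} on $\HFa(Y,\s)$. If $b_1(Y)=0$, the same holds for all four groups.
\end{prop}

\begin{proof}
The diagram $(\alpha,\beta_k)$ presents the sum of $Y$ with copies of $S^1\times S^2$. Let $g_k$ be the map from its untwisted complex to $CF^-(Y,\s)$ given by the three-handles which remove these summands. By Lemma~\ref{lem:standard}, the triple $(\alpha,\beta_k,\beta_l)$ describes zero-surgery on an unlink. Its two-handles cancel the three-handles of the labels in $S_{\tau_k}-S_{\tau_l}$. The cobordism maps are invariants of the cobordism, obey a composition law, and reduce to the maps $\Psi$ of \cite{JTZ} on a product \cite{OS3,Ze}. Hence
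\begin{equation}\label{eq:cancel}
g_l\circ m_2(\,\cdot\,,\Theta_{kl})\simeq\Psi\circ g_k .
\end{equation}

If $b_1(Y)=0$, then $q$ is an equivalence. Forgetting the lifts and applying $g_k$ gives a map $V(k)\to CF^-(Y,\s)$. At $U=0$ and for standard circles, this is the product of the projections $\pi$, so it is a quasi-isomorphism. As the complexes are graded and bounded above, it is a quasi-isomorphism over $\F_2[U]$. So \eqref{eq:cancel} identifies the monodromy.

For general $Y$, set $U=0$, and fix disjoint arcs from $z$ to the disks $\Delta_e$, for $e\in E$. Take $\alpha=(\mu_e)$. Let $\beta_k$ consist of translates of the $\mu_e$ with $e\notin S_{\tau_k}$, together with circles missing those handles and their arcs. Admissibility is achieved by winding the latter circles. For each chain, every handle unused by its first member then lies in the region of $z$. So we can use almost complex structures which split off all these handles as product factors.

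The count in Proposition~\ref{prop:product} now applies to all unused labels at once. It shows that the $f_c$ descend along the product of the projections $\pi$ to the twisted complexes of the splittings $\tau_k$ themselves. On these, the deck transformations of unused labels act trivially. The descended formulas therefore make sense for families in $\cX$, and define local systems which are homotopy invariant by the argument of Proposition~\ref{prop:indep}. They agree with $V$ at $U=0$ for families in $\cR$, and hence for all finite families.

Taking the colimit along $q$ now amounts to forgetting the lifts. The map along an edge becomes $y\mapsto g_l\,m_2(y\times\theta^-,\Theta_{kl})$, with one factor $\theta^-$ for each unused label. Since $g_k(y\times\theta^-)=y$, this is $\Psi$ by \eqref{eq:cancel}.
\end{proof}

\subsection{Further remarks}
Theorem~\ref{thm:main} gives homomorphisms
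\[
\pi_i\Diff(Y,B)\longrightarrow H_i\big(\mathrm{End}_{\Z[U]}\,CF^-(Y,\s)\big),\qquad i\ge1 .
\]
The homotopy colimit of $CF^-(\cY,\s)$ over $P$ is a Floer homology group for the family. It is the limit of a spectral sequence starting from the homology of $P$ with local coefficients in $HF^-(Y,\s)$. Finally, a bundle of three-manifolds with no framed section acquires one over its oriented vertical frame bundle, and the theorem applies there.

\begin{thebibliography}{99}

\bibitem{AM} M.~Abouzaid and C.~Manolescu, \emph{Canonical orientations in Heegaard Floer theory}, arXiv:2510.20062.

\bibitem{BBS} R.~Boyd, C.~Bregman and J.~Steinebrunner, \emph{Moduli spaces of 3-manifolds with boundary are finite}, arXiv:2404.12748.

\bibitem{DS} S.~Donaldson and I.~Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology 42 (2003).

\bibitem{Fa} G.~Faonte, \emph{Simplicial nerve of an $A_\infty$-category}, Theory Appl. Categ. 32 (2017).

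\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Ga} M.~Gartner, \emph{Projective naturality in Heegaard Floer homology}, arXiv:1908.06237.

\bibitem{Ha1} A.~Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology 15 (1976).

\bibitem{Ha2} A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).

\bibitem{HHSZ} K.~Hendricks, J.~Hom, M.~Stoffregen and I.~Zemke, \emph{Naturality and functoriality in involutive Heegaard Floer homology}, arXiv:2201.12906.

\bibitem{HL} K.~Hendricks and R.~Lipshitz, \emph{Involutive bordered Floer homology}, arXiv:1706.06557.

\bibitem{HLS} K.~Hendricks, R.~Lipshitz and S.~Sarkar, \emph{A flexible construction of equivariant Floer homology and applications}, J. Topol. 9 (2016).

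\bibitem{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. 166 (2017).

\bibitem{JM} J.~Johnson and D.~McCullough, \emph{The space of Heegaard splittings}, arXiv:1011.0702.

\bibitem{JTZ} A.~Juh\'asz, D.~Thurston and I.~Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. 273 (2021).

\bibitem{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Ma} C.~Manolescu, \emph{Lectures on the triangulation conjecture}, arXiv:1607.08163.

\bibitem{OS1} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. 159 (2004).

\bibitem{OS2} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{OS3} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).

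\bibitem{P1} T.~Perutz, \emph{Lagrangian matching invariants for fibred four-manifolds: I}, Geom. Topol. 11 (2007).

\bibitem{P2} T.~Perutz, \emph{Hamiltonian handleslides for Heegaard Floer homology}, arXiv:0801.0564.

\bibitem{Ran} Z.~Ran, \emph{A note on Hilbert schemes of nodal curves}, J. Algebra 292 (2005).

\bibitem{Ri} R.~Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968).

\bibitem{ST} M.~Scharlemann and A.~Thompson, \emph{Heegaard splittings of $(\text{surface})\times I$ are standard}, Math. Ann. 295 (1993).

\bibitem{Se} P.~Seidel, \emph{Fukaya Categories and Picard--Lefschetz Theory}, European Math. Soc., 2008.

\bibitem{Va} J.~Varouchas, \emph{Stabilit\'e de la classe des vari\'et\'es k\"ahl\'eriennes par certains morphismes propres}, Invent. Math. 77 (1984).

\bibitem{We} M.~Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005).

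\bibitem{Ze} I.~Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\end{thebibliography}

\end{document}
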